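\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3.2cm,vmargin=3.2cm]{geometry}
\usepackage{amsfonts,amssymb,amsmath,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\so}{\mathring{\sigma}}

\begin{document}

\begin{center}
{\bf\LARGE Stability, index and genus of CMC surfaces}

\medskip
{\bf\LARGE in nonnegative scalar curvature}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{0.8cm}

\begin{quote}
{\small
\noindent{\bf Abstract}\hspace*{0.1cm}
Consider a Riemannian 3-manifold that can be conformally immersed in the round 3-sphere, for instance a simply connected conformally flat one. Souam proved that if its Ricci curvature is nonnegative, then its closed connected orientable stable CMC surfaces and index one minimal surfaces have genus at most one. We obtain this conclusion when only the scalar curvature $S$ is nonnegative. It is even enough that $S+6H^2$ have nonnegative integral over the surface. Neither the genus bound nor the coefficient $6$ can be improved.

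We then drop the conformal hypothesis and the restriction on the index. In any 3-manifold with $S\ge0$, a closed connected orientable two-sided CMC surface of index $k\geq1$ has genus at most $15k$. The bound becomes $4k$ if the manifold immerses conformally in the 3-sphere, or if its Ricci curvature is nonnegative. These estimates come from an inequality for Schr\"odinger operators on surfaces, which also gives the sharp asymptotic constant $\pi$ in the Yang--Yau inequality for large genus.

\vspace*{0.2cm}
\noindent{\bf Keywords}\hspace*{0.1cm} Constant mean curvature, minimal surfaces, Morse index, scalar curvature, eigenvalue bounds.

\vspace*{0.2cm}
\noindent{\bf Mathematics Subject Classification (2020)}\hspace*{0.1cm} 53C42, 49Q10, 58J50.
}
\end{quote}

\section{Introduction}

Two classes of closed surfaces arise from the basic variational problems for area in a Riemannian 3-manifold $M$. Minimization with a volume constraint produces stable surfaces of constant mean curvature (CMC), and one-parameter min-max produces minimal surfaces of index one. In both classes the Jacobi operator has at most one negative eigenvalue. One would like to know how far this restricts the genus $g$ when $M$ is positively curved in some sense. Surfaces in this introduction are closed, connected, orientable and two-sided.

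When $\Ric\ge0$, Ros \cite{ros06} showed that $g\le3$. Genus three occurs in a flat torus \cite{ross}, and also for a positively curved metric on $\mathbb{RP}^3$ \cite{rosRP3}. Souam \cite{souam13} lowered the bound to $g\le1$ when, in addition, $M$ has a conformal immersion into $\mathbb S^3$, and he showed that the tori are then minimal, embedded and conformally square. Under the much weaker condition that the scalar curvature $S$ is nonnegative, the known bound for stable CMC surfaces in simply connected conformally flat manifolds is $g\le3$ \cite[Theorem 3.1(ii) of the arXiv version]{souam10}.

We prove that the optimal bound $g\le1$ holds under the scalar curvature condition (Theorem \ref{main}). All that is needed is $\int_\Sigma(S+6H^2)\,dA\ge0$, where $H$ is the mean curvature. So the result also covers, for example, surfaces with $H\ge1$ in manifolds with $S\ge-6$. It restricts the topology of isoperimetric regions as well (Corollary \ref{isop}). The proof uses the two kinds of test maps found in \cite{souam10,souam13}. One bounds the Willmore energy from below and the other bounds it from above, and for $g\geq2$ the two bounds are incompatible. The examples of Section \ref{examples} show that the coefficient $6$ is optimal, and that the stable tori no longer have to be minimal or square.

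It is natural to ask what remains without the conformal hypothesis, and for an arbitrary index $k$. Caniato \cite{caniato} recently proved, for minimal surfaces, that $g\le8k$ if $\Ric>0$ and $g\le 8k+1$ if $\Ric\ge0$. For closed $M$ with $S>0$ he obtained $g\le Ck$, with a constant $C$ that depends on the metric of $M$. We show that for CMC surfaces with $k\ge1$ one has
\[
g\le15k\quad\text{in every 3-manifold with } S\ge0,
\]
and that $g\le4k$ if either $\Ric\ge0$, or $S\geq0$ and $M$ immerses conformally in $\mathbb S^3$ (Theorem \ref{index}). We do not claim that $15$ and $4$ are optimal. In particular, the best constant in positive Ricci curvature, asked for in \cite{caniato}, is now known to lie in $[3,4]$ instead of $[3,8]$, but we have not determined it.

Theorem \ref{index} follows from an inequality for Schr\"odinger operators (Theorem \ref{spectral}), whose proof builds on several earlier ideas. Bourguignon, Li and Yau \cite{BLY} used the projector onto a holomorphic curve in projective space as a test map. Ros \cite{ros3,roslarge} and Karpukhin and Vinokurov \cite{KV} added the projector onto its tangent line, which improves the bounds on the first eigenvalue. Caniato \cite{caniato} found how to use the first of these maps when there are $k$ negative eigenvalues. We use the osculating spaces of all orders, with weights, and let their number tend to infinity. A by-product is that the supremum $\Lambda_1(g)$ of $\lambda_1\cdot\text{area}$ in genus $g$ satisfies $\limsup\Lambda_1(g)/g=\pi$ (Corollary \ref{laplace}). The best previous upper bound we know is $4(3-\sqrt5)\pi\approx3.056\,\pi$ \cite{roslarge}.

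\section{Preliminaries}\label{prelim}

Throughout, $\Sigma$ is a closed orientable surface immersed in $M$ with a global unit normal $N$ and constant mean curvature $H$, possibly zero. Here $H$ is the average of the principal curvatures. We write $\sigma$ for the second fundamental form, $\so$ for its traceless part, $K$ for the Gauss curvature of $\Sigma$, and $S=\tr\Ric$. The manifold $M$ need not be complete. Set
\[
V=|\sigma|^2+\Ric(N),\qquad L=\Delta+V,\qquad Q(u,u)=\int_\Sigma\big(|\nabla u|^2-Vu^2\big)\,dA .
\]
The \emph{index} of $\Sigma$, or of $L$, is the largest dimension of a space of functions on which $Q$ is negative definite. No volume constraint is imposed in this definition. The surface is a \emph{stable} CMC surface if $Q(u,u)\ge0$ whenever $\int_\Sigma u\,dA=0$. Every two-dimensional space contains a nonzero function of mean zero, so a stable CMC surface has index at most one.

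Let $K_s$ be the sectional curvature of $M$ on the tangent plane of $\Sigma$, and let $e_1,e_2$ be an orthonormal basis of that plane. The Gauss equation $K=K_s+H^2-\frac12|\so|^2$ and the identity $\Ric(N)=\frac12S-K_s$ give
\begin{equation}\label{gauss}
V=\tfrac12\big(S+6H^2+|\so|^2\big)-K=\Ric(e_1)+\Ric(e_2)+4H^2-2K .
\end{equation}
For $\Sigma$ connected of genus $g$, put
\[
P=\frac12\int_\Sigma(S+6H^2)\,dA,\qquad W=\int_\Sigma(H^2+K_s)\,dA .
\]
By the Gauss--Bonnet formula, $W=\frac12\int_\Sigma|\so|^2dA-4\pi(g-1)$. Hence
\begin{equation}\label{total}
\int_\Sigma V\,dA=P+\frac12\int_\Sigma|\so|^2\,dA+4\pi(g-1)=P+W+8\pi(g-1).
\end{equation}

The form $|\so|^2dA$ depends only on the conformal class of the ambient metric, and therefore so does the Willmore energy $W$. In $\mathbb S^3$ the integrand of $W$ is at least $1$. This gives the following standard fact (see \cite{LY,souam13}).

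\begin{proposition}\label{willmore}
Let $\Sigma$ be connected, let $F:M\to\mathbb S^3$ be a conformal immersion, and let $\Psi:\Sigma\to\mathbb S^3\subset\mathbb R^4$ be the immersion of $\Sigma$ followed by $F$. Then
\[
0<\int_\Sigma|\nabla\Psi|^2\,dA=2\operatorname{area}(\Psi)\le2W .
\]
\end{proposition}

Such a map $F$ exists when $M$ is simply connected and conformally flat, namely the developing map. The next lemma is the usual balancing argument, together with its equality case.

\begin{lemma}\label{test}
Let $\Sigma$ be connected and of index at most one, and let $\Psi_0:\Sigma\to\mathbb S^n\subset\mathbb R^{n+1}$ be a nonconstant branched conformal map. There is a M\"obius transformation $T$ of $\mathbb S^n$ such that $\Psi=T\circ\Psi_0$ satisfies
\[
\int_\Sigma V\,dA\le\int_\Sigma|\nabla\Psi|^2\,dA .
\]
If equality holds, then $V=|\nabla\Psi|^2$ at every point.
\end{lemma}

\begin{proof}
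Let $\varphi>0$ be a first eigenfunction of $L$. On the functions orthogonal to $\varphi$, the form $Q$ is nonnegative and vanishes only on the kernel of $L$. By the lemma of Hersch, Yang--Yau and Li--Yau \cite{hersch,YY,LY}, we can choose $T$ so that $\int_\Sigma\Psi\varphi\,dA=0$. Adding the inequalities $Q(\Psi_i,\Psi_i)\ge0$ and using $|\Psi|=1$ gives the claim. In case of equality we have $L\Psi=0$, so $0=\langle L\Psi,\Psi\rangle=V-|\nabla\Psi|^2$.
\end{proof}

\section{Main result}

\begin{theorem}\label{main}
Let $M$ be a Riemannian 3-manifold with a conformal immersion into $\mathbb S^3$, for example a simply connected conformally flat one. Let $\Sigma$ be a closed orientable CMC surface immersed in $M$, of index at most one. This includes stable CMC surfaces and index one minimal surfaces.
\begin{enumerate}[\sf (i)]
\item If $\Sigma$ is connected and has genus $g\ge1$, then
\begin{equation}\label{maineq}
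\int_\Sigma(S+6H^2)\,dA<8\pi\left(\left\lfloor\frac{g+3}2\right\rfloor-2g+2\right).
\end{equation}
In particular, a connected $\Sigma$ with $\int_\Sigma(S+6H^2)\,dA\ge0$ is a sphere or a torus.
\item Suppose that $S+6H^2\ge0$ along $\Sigma$, as is the case when $M$ has nonnegative scalar curvature. Then every component of $\Sigma$ is a sphere, with the possible exception of a single torus.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Apply Lemma \ref{test} to the immersion of $\Sigma$ in $\mathbb S^3$. Proposition \ref{willmore} holds with $T\circ F$ in place of $F$, so we get a conformal immersion $\Psi:\Sigma\to\mathbb S^3$ with
\begin{equation}\label{one}
\int_\Sigma V\,dA\le\int_\Sigma|\nabla\Psi|^2\,dA\le2W .
\end{equation}
Next, $\Sigma$ carries a nonconstant meromorphic function of degree at most $\lfloor(g+3)/2\rfloor$ \cite[Chapter 2]{GH}. Lemma \ref{test} then gives a nonconstant holomorphic map $\phi:\Sigma\to\mathbb S^2$ with
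\begin{equation}\label{two}
\int_\Sigma V\,dA\le\int_\Sigma|\nabla\phi|^2\,dA=8\pi\deg\phi\le8\pi\left\lfloor\frac{g+3}2\right\rfloor .
\end{equation}
We eliminate $W$ by means of \eqref{total} and \eqref{one}, and then use \eqref{two}:
\[
2P+16\pi(g-1)=2\int_\Sigma V\,dA-2W\le\int_\Sigma V\,dA\le8\pi\left\lfloor\frac{g+3}2\right\rfloor .
\]
This is \eqref{maineq} with a weak inequality.

Suppose that equality holds. Then \eqref{one} and \eqref{two} are equalities, and Lemma \ref{test} gives $|\nabla\Psi|^2=V=|\nabla\phi|^2$ everywhere. The left side never vanishes, because $\Psi$ is an immersion. The right side vanishes somewhere, because $g\ge1$ forces $\phi$ to have a branch point. This contradiction proves \eqref{maineq}. The right side of \eqref{maineq} is zero for $g=2$ and negative for $g\ge3$, which gives the last assertion of (i).

(ii) The index of $\Sigma$ is the sum of the indices of its components. By (i), each component has genus at most one. On a component of index zero, $Q(1,1)\ge0$ and \eqref{total} give $P+W+8\pi(g-1)\le0$. Since $P\ge0$ and $W>0$, that component is a sphere. At most one component has positive index.
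\end{proof}

\begin{remark}
Conformal flatness alone is not enough for Theorem \ref{main}. The Schwarz P surface has genus three and is a stable CMC surface in a flat 3-torus \cite{ross}.
\end{remark}

The boundary of an isoperimetric region in a closed 3-manifold is a smooth stable CMC surface, possibly disconnected. Theorem \ref{main}(ii) therefore has the following consequence.

\begin{corollary}\label{isop}
For a conformally flat metric of nonnegative scalar curvature on the 3-sphere, the boundary of every isoperimetric region consists of spheres and at most one torus.
\end{corollary}

Stable tori exist for some of these metrics (Proposition \ref{tori}). We do not know whether a torus can occur in the boundary of an isoperimetric region.

\section{Arbitrary manifolds and arbitrary index}

\begin{theorem}\label{index}
Let $\Sigma$ be a closed connected orientable two-sided CMC surface of genus $g$, immersed in any Riemannian 3-manifold $M$. Suppose that its index is at most $k$, where $k\ge1$ is an integer.
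\begin{enumerate}[\sf (i)]
\item We have $\displaystyle\int_\Sigma\big(S+6H^2+|\so|^2\big)\,dA<32\pi k$.
\item If $\int_\Sigma(S+6H^2)\,dA\ge0$, then $g\le15k$.
\item If $\Ric\ge0$ along $\Sigma$, then $g\le4k$. The same bound holds if $M$ has a conformal immersion into $\mathbb S^3$ and $\int_\Sigma(S+6H^2)\,dA\ge0$.
\end{enumerate}
\end{theorem}

For $k=1$, the bound in (i) is essentially a known consequence of \eqref{total} and \eqref{two}; see \cite{CY}. For general $k$, it shows that $S\ge S_0>0$ implies $\operatorname{area}(\Sigma)<32\pi k/S_0$ and $\int_\Sigma|\sigma|^2dA<32\pi k$. Linear bounds of this kind were proved in \cite{caniato} for minimal surfaces, with constants depending on $M$.

Theorem \ref{index} will be deduced from an intrinsic statement, in which $V$ is an arbitrary function. For a function $a$ on $[0,1]$, write $\Var(a)=\int_0^1a^2-\big(\int_0^1a\big)^2$.

\begin{theorem}\label{spectral}
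Let $\Sigma$ be a closed connected orientable Riemannian surface of genus $g$, and let $V\in C^\infty(\Sigma)$. Suppose that $\Delta+V$ has index at most $k$, where $k\ge1$ is an integer. Then, for every nonconstant nonincreasing function $a\in C^1([0,1])$,
\begin{equation}\label{speq}
\int_\Sigma V\,dA\le\frac{4\pi}{\Var(a)}\int_0^1\big(ks+(g-1)s^2\big)\,a'(s)^2\,ds .
\end{equation}
\end{theorem}

For $g=0$, $k=1$ and $a(s)=1-s$, the right side is Hersch's sharp constant $8\pi$. The right side is always nonnegative, so in the proof we may assume that
\[
m:=\int_\Sigma V\,dA>0 .
\]

We need three lemmas. The first replaces $V$ by a nonnegative potential with the same integral. A reduction of this type is due to Grigor'yan, Nadirashvili and Sire \cite{GNS}; we obtain it from an obstacle problem.

\begin{lemma}\label{obstacle}
There are a measure $\mu=U\,dA$, with $U\ge0$ bounded and $\mu(\Sigma)=m$, and functions $\varphi_1,\dots,\varphi_l$, orthonormal in $L^2(\mu)$, with $l\le k$, such that
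\begin{equation}\label{poincare}
\int_\Sigma|\nabla u|^2\,dA\ge\int_\Sigma u^2\,d\mu-\sum_{i=1}^l\Big(\int_\Sigma u\varphi_i\,d\mu\Big)^2\qquad\text{for all }u\in W^{1,2}(\Sigma).
\end{equation}
\end{lemma}

\begin{proof}
Minimize $\int_\Sigma\big(\frac12|\nabla w|^2+Vw\big)dA$ among nonnegative $w\in W^{1,2}(\Sigma)$. The functional is coercive on this set, by the Poincar\'e inequality and because $m>0$. So a minimizer $w$ exists. By the standard regularity theory for the obstacle problem \cite[Chapter IV]{KS}, $w\in W^{2,p}$ for all $p<\infty$, and $U:=V-\Delta w$ satisfies
\[
U\ge0,\qquad wU=0\qquad\text{a.e.}
\]
As $\Delta w=0$ a.e.\ on $\{w=0\}$, the function $U$ is bounded. Also $\int_\Sigma U\,dA=m$.

The expression $\int\langle\nabla u,\nabla v\rangle\,dA+\int uv\,d\mu$ is an equivalent scalar product on $W^{1,2}(\Sigma)$, and the form $\int uv\,d\mu$ is compact with respect to it. So the problem $-\Delta\varphi=\lambda U\varphi$ has finitely many eigenvalues $\lambda<1$, counted with multiplicity. Let $\varphi_1,\dots,\varphi_l$ be corresponding eigenfunctions, orthonormal in $L^2(\mu)$. Given $u$, let $\tilde u$ be its component orthogonal to the $\varphi_i$. The spectral theorem gives $\int|\nabla u|^2dA\ge\int|\nabla\tilde u|^2dA\ge\int\tilde u^2d\mu$, which is \eqref{poincare}.

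It remains to prove that $l\le k$. Let $u\ne0$ be a linear combination of the $\varphi_i$. Then $u\in W^{2,p}$ for all $p<\infty$, and $w\Delta u=0$ a.e.\ because $wU=0$. Hence
\[
\int_\Sigma(U-V)u^2\,dA=-\int_\Sigma w\,\Delta(u^2)\,dA=-2\int_\Sigma w|\nabla u|^2\,dA\le0 .
\]
Therefore $\int(|\nabla u|^2-Vu^2)\,dA\le\int|\nabla u|^2dA-\int u^2d\mu<0$, and so $l\le k$.
\end{proof}

We now construct the test maps. Orient $\Sigma$, regard it as a Riemann surface, and fix an integer $r\ge2$. By the Riemann--Roch theorem, a line bundle $\mathcal L$ of degree $g-1+r$ has $r$ linearly independent holomorphic sections. In a local coordinate $z$ and a local trivialization, they form a holomorphic map $f$ with values in $\mathbb C^r$. For $1\le j\le r$, set
\[
\xi_j=f\wedge f'\wedge\dots\wedge f^{(j-1)} .
\]
This is a global holomorphic section of $\Lambda^j\mathbb C^r\otimes\mathcal L^j\otimes\mathcal K^{j(j-1)/2}$, where $\mathcal K$ is the canonical bundle. In any basis of $\mathbb C^r$, each coordinate of $\xi_j$ is the Wronskian of $j$ linearly independent holomorphic functions. Thus
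\begin{equation}\label{wronski}
\text{in any basis of $\mathbb C^r$, each coordinate of $\xi_j$ has finitely many zeros.}
\end{equation}
After its zeros are divided out, $\xi_j$ defines a holomorphic subbundle $E_j\subset\Sigma\times\mathbb C^r$ of rank $j$, the bundle of osculating spaces \cite[Chapter 2, Section 4]{GH}. Its degree satisfies
\begin{equation}\label{degree}
d_j:=-\deg E_j\le j(g-1+r)+j(j-1)(g-1)=jr+j^2(g-1).
\end{equation}
We have $E_j\subset E_{j+1}$, and $\partial_z$ maps local holomorphic sections of $E_j$ to sections of $E_{j+1}$. Put $E_0=0$. Let $\Pi_j$ be the orthogonal projection onto $E_j$, viewed as a smooth map from $\Sigma$ to the Hermitian $r\times r$ matrices with the Hilbert--Schmidt norm.

Fix numbers $c_1,\dots,c_{r-1}\ge0$, not all zero, and define
\[
G=\sum_jc_j\Pi_j,\qquad\tau=\tr G=\sum_jjc_j .
\]
The matrix $G$ is positive semidefinite. Its eigenvalues are the constants $\sum_{i\ge j}c_i$, $1\le j\le r$.

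\begin{lemma}\label{energy}
We have $\displaystyle\int_\Sigma|\nabla G|^2\,dA\le4\pi\sum_jc_j^2\big(jr+j^2(g-1)\big)$.
\end{lemma}

\begin{proof}
Let $e$ be a local holomorphic section of $E_j$. Differentiating $\Pi_je=e$ gives
\[
(\partial_{\bar z}\Pi_j)e=0,\qquad(\partial_z\Pi_j)e=(I-\Pi_j)\partial_ze .
\]
The adjoint of the first relation is $\Pi_j\partial_z\Pi_j=0$. Together with $\Pi_j^2=\Pi_j$, it yields $\partial_z\Pi_j=(\partial_z\Pi_j)\Pi_j$. So $\partial_z\Pi_j$ vanishes on $E_j^\perp$ and on $E_{j-1}$, and its range lies in $E_{j+1}\cap E_j^\perp$. It follows that the matrices $\partial_z\Pi_j$ are mutually orthogonal, and $|\nabla G|^2=\sum_jc_j^2|\nabla\Pi_j|^2$.

Let $\eta$ be a nonvanishing local holomorphic section of $\Lambda^jE_j$. The curvature formula for a holomorphic subbundle of a trivial bundle reads $|\partial_z\Pi_j|^2=\partial_z\partial_{\bar z}\log|\eta|^2$. With $z=x+iy$, we get
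\[
\int_\Sigma|\nabla\Pi_j|^2\,dA=4\int_\Sigma\partial_z\partial_{\bar z}\log|\eta|^2\,dx\,dy=4\pi d_j .
\]
Now apply \eqref{degree}.
\end{proof}

Replacing $f$ by $Af$, with $A\in SL(r,\mathbb C)$, amounts to another choice of the $r$ sections, so all of the above remains valid. We use this freedom to balance $G$, by a convexity argument of Kempf--Ness type.

\begin{lemma}\label{balance}
After replacing $f$ by $Af$ for a suitable $A\in SL(r,\mathbb C)$, we have
\[
\int_\Sigma G\,d\mu=\frac{\tau m}{r}\,I .
\]
\end{lemma}

\begin{proof}
Let $A$ act on $\Lambda^j\mathbb C^r$ in the natural way, and consider the smooth function
\[
\Phi(A)=\sum_jc_j\int_\Sigma\log\frac{|A\xi_j|}{|\xi_j|}\,d\mu
\]
on $SL(r,\mathbb C)$. We claim that it attains its minimum. It is invariant under left multiplication by $SU(r)$. So it suffices to consider $A=e^{tY}$, with $t\ge0$ and $Y$ traceless Hermitian of norm one.

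Let $y_1\ge\dots\ge y_r$ be the eigenvalues of $Y$. In an orthonormal eigenbasis, $|e^{tY}\xi_j|^2$ is a nonnegative combination of exponentials in $t$. Hence $t\mapsto\Phi(e^{tY})$ is convex, and it vanishes at $t=0$. By \eqref{wronski}, the exponential $e^{2t(y_1+\dots+y_j)}$ has a positive coefficient outside a finite subset of $\Sigma$. Dominated convergence gives
\[
\lim_{t\to\infty}\frac{\Phi(e^{tY})}t=m\sum_{j=1}^{r-1}c_j(y_1+\dots+y_j)>0 .
\]
Thus each $Y$ has a time $t>0$ at which $\Phi(e^{tY})>0$. This inequality persists for nearby $Y$ by continuity, and for all larger $t$ by convexity. By compactness, there is a $t_0$ such that $\Phi(e^{tY})>0$ for all $t\ge t_0$ and all $Y$. As $\Phi(I)=0$, the claim follows.

Let $A$ be a minimum point, and let $G$ be the map built from $Af$. For every traceless Hermitian $Y$,
\[
0=\frac{d}{dt}\Big|_{t=0}\Phi(e^{tY}A)=\int_\Sigma\tr(YG)\,d\mu .
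\]
So $\int_\Sigma G\,d\mu$ is a multiple of the identity, and its trace is $\tau m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spectral}]
Adding a constant to $a$, we may assume that $a(1)=0$. Let $n$ be a large integer, and put
\[
r=nk,\qquad a_j=a(j/n)\quad(1\le j\le n),\qquad c_j=a_j-a_{j+1}\quad(1\le j<n),
\]
with $c_j=0$ for $j\ge n$. Then $|G|^2=\sum_ja_j^2$ and $\tau=\sum_ja_j$. Balance $G$ as in Lemma \ref{balance}.

We estimate the contribution of the $\varphi_i$ as Caniato \cite{caniato} does for $G=\Pi_1$. For a Hermitian matrix $X$, the Cauchy--Schwarz inequality gives $(\tr GX)^2\le\tau\tr(GX^2)$, since $G\ge0$. Therefore
\[
\int_\Sigma(\tr GX)^2\,d\mu\le\frac{\tau^2m}r\,|X|^2 .
\]
For $X_i=\int_\Sigma G\varphi_i\,d\mu$, this yields
\[
|X_i|^2=\int_\Sigma\tr(GX_i)\,\varphi_i\,d\mu\le\tau\sqrt{m/r}\;|X_i| ,
\]
that is, $|X_i|^2\le\tau^2m/r$. Apply \eqref{poincare} to the coordinates of $G$ in an orthonormal basis of the Hermitian matrices, and add. Since $l\le k$, we obtain
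\[
\int_\Sigma|\nabla G|^2\,dA\ge m\sum_ja_j^2-\frac{k\tau^2m}{r} .
\]
Combine this with Lemma \ref{energy} and divide by $n$:
\[
m\Bigg(\frac1n\sum_ja_j^2-\Big(\frac1n\sum_ja_j\Big)^2\Bigg)\le\frac{4\pi}n\sum_{j=1}^{n-1}(nc_j)^2\Big(k\,\frac jn+(g-1)\frac{j^2}{n^2}\Big).
\]
As $n\to\infty$, these Riemann sums converge to the integrals in \eqref{speq}.
\end{proof}

Three choices of the function $a$ will be used.

\begin{proposition}\label{choices}
Under the hypotheses of Theorem \ref{spectral}:
\begin{enumerate}[\sf (a)]
\item $\int_\Sigma V\,dA\le\frac{27\pi}7(g-1+4k)<4\pi(g-1)+16\pi k$;
\item if $g-1\ge15k$, then $\int_\Sigma V\,dA<4\pi(g-1)$;
\item for each $\varepsilon>0$, we have $\int_\Sigma V\,dA\le(\pi+\varepsilon)g+C_\varepsilon k$, where $C_\varepsilon$ depends only on $\varepsilon$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) For $a(s)=(1-s)^{7/2}$ one finds
\[
\int_0^1sa'^2\,ds=\frac7{24},\qquad\int_0^1s^2a'^2\,ds=\frac7{96},\qquad\Var(a)=\frac18-\frac4{81}=\frac{49}{648}.
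\]
Insert these values in \eqref{speq}.

(b) Take $a(s)=b(1+15s)$, where $b(x)=8x^{-1/2}+\log x$. On $[1,16]$ we have $b'(x)=-(4-\sqrt x)\,x^{-3/2}\le0$. Using $k\le(g-1)/15$ and changing variables in \eqref{speq}, we get $\int_\Sigma V\,dA\le4\pi(g-1)\,I_1/I_2$, where
\[
I_1=\int_1^{16}x(x-1)\,b'^2\,dx,\qquad I_2=\int_1^{16}b^2\,dx-\frac1{15}\Big(\int_1^{16}b\,dx\Big)^2 .
\]
Let $\ell=\log16=2.7725887\ldots$ Then $\int_1^{16}b\,dx=16\ell+33$ and $\int_1^{16}b^2dx=16\ell^2+160\ell-162$. We find
\[
I_1=15\ell-36<5.59,\qquad I_2=\frac{1344\ell-16\ell^2-3519}{15}>5.62 .
\]

(c) Take $a(s)=(s+\delta)^{-1/2}$ with $\delta>0$ small, and let $\ell_\delta=\log(1+1/\delta)$. Then $\int_0^1s^2a'^2ds\le\ell_\delta/4$ and $\Var(a)\ge\ell_\delta-4$. So the coefficient of $g-1$ in \eqref{speq} is positive and at most $\pi\ell_\delta/(\ell_\delta-4)$. This bound tends to $\pi$ as $\delta\to0$.
\end{proof}

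\begin{proof}[Proof of Theorem \ref{index}]
Take $V=|\sigma|^2+\Ric(N)$. Part (i) follows from the first equality in \eqref{total} and Proposition \ref{choices}(a).

In case (ii), the same equality gives $\int_\Sigma V\,dA\ge4\pi(g-1)$. By Proposition \ref{choices}(b) we must have $g-1<15k$.

In both cases of (iii) we have $\int_\Sigma V\,dA\ge8\pi(g-1)$. When $\Ric\ge0$, this follows from the last expression in \eqref{gauss}. In the conformal case it follows from \eqref{total}, since $P\ge0$ and $W>0$. Proposition \ref{choices}(a) now gives $g-1<4k$.
\end{proof}

We close the section with the consequence for the Laplacian. Let $0=\lambda_0<\lambda_1\le\cdots$ be its eigenvalues. The operator $\Delta+\lambda_k$ has index at most $k$, so Proposition \ref{choices}(c) applies with $V=\lambda_k$.

\begin{corollary}\label{laplace}
Every closed connected orientable Riemannian surface of genus $g$ satisfies
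\[
\lambda_k\operatorname{area}(\Sigma)\le(\pi+\varepsilon)g+C_\varepsilon k\qquad(k\ge1,\ \varepsilon>0).
\]
Moreover, $\limsup_{g\to\infty}\Lambda_1(g)/g=\pi$.
\end{corollary}

The lower bound in the last assertion is due to Hide and Magee \cite{HM}, who found closed hyperbolic surfaces with $g\to\infty$ and $\lambda_1\to1/4$. These surfaces have area $4\pi(g-1)$. Bounds of the form $Ag+Bk$, with universal but non-sharp constants, go back to Hassannezhad \cite{has}.

\section{Examples of metrics with stable surfaces}\label{examples}

Let $ds_0^2$ be the round metric of $\mathbb S^3$. The metric $e^{2\psi}ds_0^2$ has scalar curvature
\begin{equation}\label{scal}
S=e^{-2\psi}\big(6-4\Delta\psi-2|\nabla\psi|^2\big),
\end{equation}
where the derivatives refer to $ds_0^2$. We will use the following observation: if $V$ is constant on a connected CMC surface $\Sigma$ and $0<V<\lambda_1(\Sigma)$, then $\Sigma$ is stable and has index one.

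Tori cannot be excluded from Theorem \ref{main}, as the examples in \cite{souam13} already show. Our first example is a variant of those. It shows that the rigidity of the tori is lost when one passes from Ricci to scalar curvature.

\begin{proposition}\label{tori}
On $\mathbb S^3\subset\mathbb C^2$, let $y=|z_1|^2-|z_2|^2$. The metric $e^{y^2/3}ds_0^2$ has positive scalar curvature. For small $|c|$, the torus $T_c=\{y=c\}$ is a stable CMC surface of index one. If $c\ne0$, it is neither minimal nor conformally square.
\end{proposition}

\begin{proof}
We have $\Delta y=-8y$ and $|\nabla y|^2=4(1-y^2)$. With $\psi=y^2/6$, formula \eqref{scal} gives
\[
e^{2\psi}S=\tfrac23+16y^2-\tfrac89y^2(1-y^2)>0 .
\]
Each $T_c$ is an orbit of the isometry group $U(1)\times U(1)$, so $H$ and $V$ are constant on it. Along the Clifford torus $T_0$, both $\psi$ and $d\psi$ vanish. Hence $H=0$, $K=0$, $|\so|^2=2$ and $\lambda_1(T_0)=2$. By \eqref{gauss}, $V=\frac12(\frac23+2)=\frac43$ on $T_0$. So $0<V<\lambda_1$ on $T_c$ for small $|c|$.

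The area of $T_c$ is $2\pi^2e^{c^2/3}\sqrt{1-c^2}$. Its derivative is nonzero for $c\ne0$, so $T_c$ is then not minimal. Finally, $T_c$ is a flat rectangular torus whose sides have ratio $\sqrt{(1+c)/(1-c)}$.
\end{proof}

The second example shows that the pointwise condition $S+6H^2\ge0$ along $\Sigma$ cannot be weakened to $S+6H^2\geq-\varepsilon$.

\begin{proposition}\label{sharp}
Let $g\ge2$, $h\in\mathbb R$ and $\varepsilon>0$. There are a metric on $\mathbb S^3$ conformal to $ds_0^2$ and an embedded stable CMC surface $\Sigma$ of genus $g$ and index one, such that $H=h$ and $S+6H^2>-\varepsilon$ along $\Sigma$.
\end{proposition}

\begin{proof}
Take any closed connected embedded surface $\Sigma\subset\mathbb S^3$ of genus $g$, and let $t$ be the signed round distance to it. Choose $\psi\in C^\infty(\mathbb S^3)$ which near $\Sigma$ has the form
\[
\psi=c+t\psi_1+\tfrac12t^2\psi_2,\qquad c\in\mathbb R,\quad\psi_1,\psi_2\in C^\infty(\Sigma).
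\]
The new mean curvature is $e^{-c}(H_0+\psi_1)$, where $H_0=\frac12\Delta t$ is the round one. So we can choose $\psi_1$ to make $H=h$.

Along $\Sigma$, the function $\psi_2$ enters \eqref{scal} only through the term $-4e^{-2c}\psi_2$. It does not affect the induced metric or the second fundamental form. By \eqref{gauss}, we can therefore choose $\psi_2$ so that $V=\frac12\lambda_1(\Sigma)$. Then $\Sigma$ is stable and has index one, and
\[
S+6H^2=2V+2K-|\so|^2>2K-|\so|^2 .
\]
The right side is $e^{-2c}$ times its value for the round metric, so it exceeds $-\varepsilon$ when $c$ is large.
\end{proof}

Taking $h=1$, we see that for every $\beta>6$ there are stable CMC surfaces of every genus $g\geq2$ with $S+\beta H^2>0$ along them. The coefficient $6$ in Theorem \ref{main} is therefore optimal.

\end{document}
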